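# Partial regularity of energy minimizing maps into Alexandrov spaces and Finsler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Schoen–Uhlenbeck partial regularity theorem for targets with only a lower curvature bound. An energy minimizing map from a Riemannian manifold of any dimension into a compact Alexandrov space is Hölder continuous outside a closed set of codimension at least three. The estimates depend on the target only through its dimension, diameter, and lower curvature and volume bounds. The proof also covers the $p$-energy and $C^1$ Finsler targets. It adapts the splitting and hole-filling method of Bulíček and Frehse, which needs no linearized equation. We also construct a discontinuous minimizer into a finite-dimensional uniformly convex normed space.

## 1. Introduction

Let $(M,g)$ be a smooth Riemannian manifold of dimension $m\ge2$, let $1<p\le m$, and let $(X,d)$ be a complete metric space. At almost every $x$, a map $u\in W^{1,p}_{\rm loc}(M,X)$ has an approximate metric differential $s_u$, which is a seminorm on $T_xM$. Up to a constant factor, the Korevaar–Schoen energy [KS, LW1] is
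$$
E(u,\Omega)=\int_\Omega e(s_u),\qquad e(s)=\int_S s(\omega)^p\,d\omega .
$$
Here $d\omega$ is the uniform probability measure on the unit sphere $S$. We call $u$ a *minimizer* if no compactly supported modification lowers its energy.

We ask whether minimizers are partially regular when the target has curvature bounded below but not above.

### Previous results

*Smooth targets.* For closed Riemannian targets and $p=2$, Schoen and Uhlenbeck [SU] proved regularity outside a set of dimension at most $m-3$. General $p$ is treated in [HL, Lu], and finer estimates on the singular set are in [CN, NV, NVV]. The constants depend on the smooth geometry of the target.

*Upper curvature bounds.* Minimizers into CAT(0) spaces are locally Lipschitz [GS, KS]. This theory now extends to singular domains and to small balls in CAT($\kappa$) spaces [ZZ, Gig, Gen]. Maps *from* Alexandrov spaces into smooth manifolds are treated in [GJZ].

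*Lower curvature bounds.* Hölder regularity is known for **two-dimensional domains**, by Mese–Zulkowski [MZ] and Lytchak–Wenger [LW2]; see also [MVW]. In higher dimensions there are results for special singular targets, such as piecewise regular ones [Wa]. To my knowledge, no partial regularity theorem for harmonic maps into general Alexandrov spaces was known for any $m\ge3$.

*Finsler targets.* Tachikawa [Ta] proved partial regularity for $p=2$ and strongly convex Finsler structures under the restriction **$m\le4$**.

### New results

We consider two types of target.

* **(A)** $X$ is a compact Alexandrov space of dimension $n\ge 2$, with curvature $\ge-1$, diameter $\le D$ and volume $\ge v>0$. It may have boundary. The *data* are $m,p,n,D,v$.
* **(F)** $X$ is a closed manifold with a Finsler structure $F$ that is a norm on each tangent space and is $C^1$ off the zero section. Strict convexity is not assumed. The *data* are $m,p,X,F$.

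Non-reversible Finsler structures reduce to (F). Indeed, the density $\int_SF(u,du\,\omega)^p d\omega$ is unchanged when $F^p$ is replaced by its even part.

**Theorem 1.** *Let $X$ be of type (A) or (F), and let $u:M\to X$ be a minimizer. Then $u$ is locally $\alpha$-Hölder continuous outside a closed set $\Sigma$, where $\alpha\in(0,1)$ depends only on the data. If $p=m$, then $\Sigma$ is empty. If $p<m$, then*
$$
\dim_{\mathcal H}\Sigma\le k:=m-\lfloor p\rfloor-1,
$$
*and $\Sigma$ is locally finite when $k=0$.*

Call $o\in M$ *normalized* if $B_4(o)\Subset M$, $|\sec|\le1$ on $B_4(o)$, and the injectivity radius is at least $2$ on $B_1(o)$. Every point becomes normalized after rescaling $g$.

**Theorem 2.** *In the setting of Theorem 1, let $o$ be normalized.*

*(a) There are $\varepsilon_0,C>0$, depending only on the data, with the following property. If $B_r(x)\subset B_1(o)$ and $\theta:=r^{p-m}E(u,B_r(x))\le\varepsilon_0$, then*
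$$
d(u(z),u(z'))\le C\theta^{1/p}\big(d_g(z,z')/r\big)^\alpha\qquad\text{for }z,z'\in B_{r/2}(x).
$$

*(b) Suppose $p<m$ and $E(u,B_1(o))\le E_0$. For $\eta>0$ and $0<t<1$, the set $\Sigma\cap B_{1/2}(o)$ can be covered by $C(\mathrm{data},E_0,\eta)\,t^{-k-\eta}$ balls of radius $t$. If $k=0$, it has at most $C(\mathrm{data},E_0)$ points.*

Because no upper curvature bound or injectivity radius of the target enters, Theorem 2 appears to be new even for smooth Riemannian targets.

**Theorem 3.** *(a) If $V$ is a finite-dimensional normed space whose norm is $C^1$ off the origin, then every minimizer $u:M\to V$ is locally Hölder continuous on all of $M$.*

*(b) For $p=2$ and each $m\ge13$, there are a finite-dimensional uniformly convex normed space $V$ and a bounded discontinuous minimizer $u:\mathbb R^m\to V$.*

Uniformly convex normed spaces have nonpositive curvature in the sense of Busemann. So the Korevaar–Schoen regularity theorem fails for Busemann spaces, even at the level of continuity.

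Theorems 1 and 2 are sharp in three respects. The minimizer $x/|x|:\mathbb R^3\to S^2$ [BCL] shows that codimension three is optimal for $p=2$. Shrinking the target sphere shows that $\varepsilon_0$ must depend on $v$. Maps into cones over short circles show that Hölder continuity cannot be improved to Lipschitz continuity [MZ, LW2].

### Method

In an Alexandrov space, squared distance functions need not be convex on any ball, and blow-ups of the target need not be linear. This obstructs the usual proofs of $\varepsilon$-regularity. We use instead the mechanism of Bulíček and Frehse [BF2], which originates in [BF1, BFS] and has three steps.

1. An inner variation with a singular weight controls the radial derivative.
2. A *splitting condition* makes the Caccioppoli inequality with a radial cutoff see only that derivative.
3. Hole filling then gives decay beyond the critical Morrey exponent.

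Our observation is that the reflection symmetry of $d\omega$ gives the Korevaar–Schoen energy a weak splitting property, and that this property suffices. For Alexandrov targets, the test function $(u-\bar u)\zeta$ of [BF2] is replaced by the gradient flow of a strictly concave function, chosen at the scale of the mean oscillation of $u$.

## 2. Preliminaries

Constants $C$ depend only on the data unless stated otherwise, and $p'=p/(p-1)$. We fix a normalized point $o$. All balls $B_r(x)$ lie in $B_1(o)$, so normal coordinates on them distort lengths by a factor of at most $2$. Balls in $X$ are written $B(y,\rho)$. The space $X$ is doubling, with constant depending only on the data; in case (A) this follows from Bishop–Gromov.

Embed $X$ isometrically in $\ell^\infty$ with $0\in X$. We use the following standard description of Sobolev maps (see [KS, LW1] for the general theory). A map $w=(w^i)$ into a compact subset of $\ell^\infty$ is in $W^{1,p}$ exactly when each $w^i\in W^{1,p}$ and $|Dw|:=\sup_i|\nabla w^i|\in L^p$. In that case
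$$
s_w(\omega)=\sup_i|dw^i(\omega)|,\qquad C^{-1}|Dw|^p\le e(s_w)\le|Dw|^p .
$$
In a chart, on almost every line with a given direction $\omega$, the map $w$ agrees almost everywhere with an absolutely continuous curve of speed $s_w(\omega)$. Countably many directions determine a seminorm, so inequalities between metric differentials can be checked along lines.

Put
$$
O(x,r)=r^{-2m}\iint_{B_r(x)\times B_r(x)}d(u(z),u(z'))^p .
$$
Fix $p_0\in(1,p)$ with $1/p_0-1/p<1/m$. The Riesz potential bound for $|u^i-(u^i)_{B_r}|$ holds uniformly in $i$. It gives the Sobolev–Poincaré inequality
$$
\min_{y\in X}r^{-m}\!\int_{B_r(x)}\!d(u,y)^p\le C\,O(x,r)\le Cr^p\Big(r^{-m}\!\int_{B_r(x)}\!|Du|^{p_0}\Big)^{p/p_0}\le Cr^{p-m}E(u,B_r(x)).\tag{1}
$$

We also use an elementary compactness principle.

**(K)** If $a,b\ge0$ are continuous on a compact space and $a=0$ wherever $b=0$, then for each $\eta>0$ there is $C_\eta$ with $a\le\eta+C_\eta b$.

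The seminorms on $\mathbb R^m$ with $e(s)=1$ form a compact set under uniform convergence on $S$.

## 3. The weighted radial estimate

For a seminorm $s$ and a unit vector $\nu$, define
$$
q(s,\nu)=\int_Ss(\omega)^p\big((m+p)\langle\omega,\nu\rangle^2-1\big)\,d\omega .
$$

**Lemma 4.** *We have $q(s,\nu)\ge0$, with equality only if $s(\nu)=0$. Hence, for every $\eta>0$,*
$$
s(\nu)^p\le\eta\,e(s)+C_\eta\,q(s,\nu).\tag{2}
$$

*Proof.* Let $A$ be an invertible linear map. Changing variables in $\int s(Ax)^pe^{-|x|^2}dx$ and using polar coordinates gives
$$
e(s\circ A)=|\det A|^{-1}\int_Ss(\omega)^p|A^{-1}\omega|^{-m-p}\,d\omega.\tag{3}
$$
Let $A_t=I+(t-1)\nu\otimes\nu$. The function $h(t)=e(s\circ A_t)$ is convex, and $h'(1)=q(s,\nu)$ by (3). Write $\bar\omega=\omega-2\langle\omega,\nu\rangle\nu$. Then
$$
q(s,\nu)\ge h(1)-h(0)=\int_S\Big[\frac{s(\omega)^p+s(\bar\omega)^p}{2}-s\Big(\frac{\omega+\bar\omega}{2}\Big)^p\Big]d\omega .
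$$
The integrand is continuous and nonnegative, and equals $s(\nu)^p$ at $\omega=\nu$. This proves the first assertion. Inequality (2) follows from (K) and homogeneity. ∎

From now on $u$ is a minimizer and $e=e(s_u)$. Given a centre $x$, write $\varrho=d_g(x,\cdot)$ and $\nu=\nabla\varrho$.

**Lemma 5.** *There is $\kappa=\kappa(m,p)\ge0$ such that $\Theta(x,r):=\exp(\kappa r^2)\,r^{p-m}E(u,B_r(x))$ satisfies*
$$
\int_{B_r(x)\setminus B_t(x)}\frac{q(s_u,\nu)}{\varrho^{m-p}}\le\Theta(x,r)-\Theta(x,t)\qquad(0<t<r).\tag{4}
$$
*In particular, $\Theta(x,\cdot)$ is nondecreasing.*

*Proof.* Let $\Psi_t$ be the flow of a smooth vector field $Y$ compactly supported in $\Omega\Subset M$. By (3) and a change of variables,
$$
E(u\circ\Psi_t,\Omega)=\int_\Omega\int_Ss_u(\omega)^p\,|\det d\Psi_{-t}|^2\,|d\Psi_{-t}\,\omega|^{-m-p}\,d\omega .
$$
This is smooth in $t$ and minimal at $t=0$. Therefore
$$
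\int_\Omega\int_Ss_u(\omega)^p\big((m+p)\langle\nabla_\omega Y,\omega\rangle-2\operatorname{div}Y\big)\,d\omega=0 .
$$
Take $Y=\psi(\varrho)\varrho\nu$, where $\psi$ is a cutoff that is constant near $0$. Hessian comparison gives $\nabla(\varrho\nu)=I+O(\varrho^2)$, so
$$
\int\varrho\psi'(\varrho)\big(q(s_u,\nu)-e\big)+\psi(\varrho)\big(p-m+O(\varrho^2)\big)e=0 .
$$
Let $\psi$ tend to $\mathbf 1_{[0,r]}$ and write $E(r)=E(u,B_r(x))$. For almost every $r$,
$$
rE'(r)+(p-m+2\kappa r^2)E(r)\ge r\int_{\partial B_r(x)}q(s_u,\nu).
$$
Thus $\partial_r\Theta\ge r^{p-m}\int_{\partial B_r}q(s_u,\nu)$. Since $E(r)$ is absolutely continuous, integration gives (4). ∎

## 4. Contractions of the target

**Case (A).** We use the following theorem of Fujioka–Mitsuishi–Yamaguchi [FMY, Theorem 3.1(1)], based on a construction of Perelman–Petrunin [PP, 4.3]. We have multiplied their function by a constant.

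> There is $L=L(n,D,v)\ge 1$ such that for every $y\in X$ and $0<\rho<1/L$, the ball $B(y,\rho)$ lies in a convex domain $U$ which is a superlevel set of an $L\rho$-Lipschitz, $(-1)$-concave function $f$ defined on a neighbourhood of $\overline U$.

The gradient flow $\Phi_t$, $t\ge0$, of $f$ increases $f$ and so preserves $U$. Its curves have speed at most $L\rho$. Since $U$ is convex, the distance estimates of [Pe, Lemma 2.1.4] apply. Part (i) with $\lambda=-1$ and part (ii) with $\lambda=0$ give, for $z,z'\in U$,
$$
d(\Phi_tz,\Phi_tz')\le \exp(-t)\,d(z,z'),\qquad
d(\Phi_tz,z')^2\le d(z,z')^2+2t\big(f(z)-f(z')\big)+L^2\rho^2t^2 .
$$
Combining them by the semigroup property, we get
$$
d(\Phi_tz,\Phi_{t'}z')^2\le \exp(-2\min\{t,t'\})\Big[d(z,z')^2+2(t-t')\big(f(z)-f(z')\big)+L^2\rho^2(t-t')^2\Big].\tag{5}
$$

The first estimate also shows that the speed at time $t$ is at most $L\rho\exp(-t)$, and that all flow lines converge to the same point. Put $\rho_0=1/(2L)$. For $\rho\le\rho_0$, the formula $H(z,\tau)=\Phi_{-\log\tau}z$ therefore defines $H:B(y,\rho)\times[0,1]\to X$ with $H(\cdot,1)=\mathrm{id}$, $H(\cdot,0)$ constant, and
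$$
d(H(z,\tau),H(z',\tau))\le C\tau\,d(z,z'),\qquad d(H(z,\tau),H(z,\tau'))\le C\rho|\tau-\tau'|.\tag{6}
$$

**Case (F).** Fix finitely many closed coordinate balls and $\rho_0>0$ such that each $B(y,\rho_0)$ lies in one of them. In these coordinates, $H(z,\tau)=y+\tau(z-y)$ satisfies (6).

In both cases (6) gives a retraction onto $X$, by the standard Whitney construction (compare [LS]).

**Lemma 6.** *There are $\rho_1>0$ and $C$, depending only on the data, and a $C$-Lipschitz retraction $\Pi$ from $\{z\in\ell^\infty:\operatorname{dist}(z,X)<\rho_1\}$ onto $X$.*

*Proof.* If $\gamma$ is a $\lambda$-Lipschitz map from a Euclidean unit sphere to $X$ and $\lambda$ is small, then by (6) the map $\tau\omega\mapsto H(\gamma(\omega),\tau)$ is a $C\lambda$-Lipschitz extension to the ball. The same extension property follows for standard simplices of bounded dimension.

Write $\delta(z)=\operatorname{dist}(z,X)$. For each $j\in\mathbb Z$ choose a maximal $2^{-j}$-separated subset of $X$. List all pairs consisting of a net point and its scale as $(y_i,r_i)$. The sets
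$$
W_i=\{z:r_i\le\delta(z)\le2r_i,\ \|z-y_i\|\le3r_i\}
$$
cover $\ell^\infty\setminus X$. Put $\psi_i=(1-2\operatorname{dist}(\cdot,W_i)/r_i)_+$ and $\varphi_i=\psi_i/\sum_j\psi_j$. If $\psi_i(z)>0$, then $r_i/2<\delta(z)<5r_i/2$ and $\|z-y_i\|<7r_i/2$. By doubling, at most $C$ of the $\psi_i$ are positive at any point.

Hence $\varphi=(\varphi_i)$ maps $\{0<\delta<2\rho_1\}$ into the nerve of the cover of this set by the sets $\{\psi_i>0\}$, and the nerve has bounded dimension. The vertices of a simplex have comparable scales $r_i\le 4\rho_1$, and their points $y_i$ are within $Cr_i$ of each other. Send vertex $i$ to $y_i$ and extend over successive skeleta. For $\rho_1$ small, this gives a map $G$ from the nerve to $X$ that is $Cr_i$-Lipschitz on each simplex containing $i$.

Set $\Pi=G\circ\varphi$ off $X$ and $\Pi=\mathrm{id}$ on $X$. Then $\|\Pi z-z\|\le C\delta(z)$. For $z'$ sufficiently near $z\notin X$, the points $\varphi(z)$ and $\varphi(z')$ lie in one simplex, at distance at most $C\|z-z'\|/\delta(z)$. So the pointwise Lipschitz constant of $\Pi$ is at most $C$ off $X$.

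Now let $\delta(z),\delta(z')<\rho_1$. If $\|z-z'\|\le\delta(z)/2$, apply the pointwise bound along the segment from $z$ to $z'$. Otherwise
$$
\|\Pi z-\Pi z'\|\le\|z-z'\|+C\delta(z)+C\delta(z')\le C\|z-z'\|.\qquad∎
$$

## 5. The split Caccioppoli inequality

The second estimate in (7) below is our substitute for the splitting condition. Up to a small error, it bounds the flux in direction $\nu$ by the quantity controlled in (4).

**Lemma 7.** *Let $y\in X$ and $0<\rho\le\rho_0$, where $\rho_0$ is sufficiently small in terms of the data. There is a measurable vector field $J$ on $M$ such that, almost everywhere, for all unit vectors $\nu$ and all $\eta>0$,*
$$
|J|\le C\rho\,e^{1/p'},\qquad|\langle J,\nu\rangle|\le\rho\big(\eta e+C_\eta q(s_u,\nu)\big)^{1/p'}.\tag{7}
$$
*Here $C_\eta$ depends only on $\eta$ and the data. Moreover,*
$$
\int\phi\,e\le\int\langle J,\nabla\phi\rangle\tag{8}
$$
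*whenever $\phi=\zeta\cdot(\chi\circ u)$, where $\zeta\ge0$ is Lipschitz with compact support in $M$, and $\chi\ge0$ is Lipschitz on $X$ and vanishes outside $B(y,\rho/2)$.*

*Proof.* Where $u\notin B(y,\rho)$, we set $J=0$ and let the competitors $u_t$ below equal $u$.

*Case (A).* Take $f$ and $\Phi$ from Section 4, and extend $f|_{B(y,\rho)}$ to an $L\rho$-Lipschitz function on $X$. Put $s=s_u$ and $\ell=d(f\circ u)$, so that $|\ell(\omega)|\le L\rho\,s(\omega)$.

For $0\le t\le 1$ let $u_t=\Phi_{t\phi}(u)$. This is a Sobolev map, because $(x,z)\mapsto\Phi_{t\zeta(x)\chi(z)}z$, extended by $z$ off $B(y,\rho)$, is locally Lipschitz on $M\times X$. Applying (5) to difference quotients along lines gives
$$
s_{u_t}(\omega)^2\le \exp(-2t\phi)\,Q_t,\qquad Q_t=s(\omega)^2+2t\,\ell(\omega)\,d\phi(\omega)+t^2L^2\rho^2\,d\phi(\omega)^2 .
$$
Since $|\ell|\le L\rho s$, we can write $Q_t=|a+tb|^2$ with $a,b\in\mathbb R^2$, $|a|=s(\omega)$ and $|b|=L\rho|d\phi(\omega)|$. Thus $Q_t^{p/2}$ is $C^1$ in $t$, with derivative bounded by the locally integrable function $p(|a|+|b|)^p$. Minimality and dominated convergence give
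$$
0\le p\int\!\!\int_S\big(-\phi\,s(\omega)^p+s(\omega)^{p-2}\ell(\omega)\,d\phi(\omega)\big)\,d\omega ,
$$
where $s^{p-2}\ell$ means $0$ when $s(\omega)=0$. This is (8) with
$$
J=\int_Ss(\omega)^{p-2}\ell(\omega)\,\omega\,d\omega .
$$

The first bound in (7) is immediate. For the second, suppose $q(s,\nu)=0$. Then $s(\nu)=0$ by Lemma 4, and hence $\ell(\nu)=0$. Both $s$ and $\ell$ are then invariant under the reflection $\omega\mapsto\bar\omega$, while $\langle\omega,\nu\rangle$ changes sign. So $\langle J,\nu\rangle=0$.

Now $J/\rho$ is a continuous function of $(s,\ell/\rho)$, homogeneous of degree $p-1$. Apply (K) to $|\langle J/\rho,\nu\rangle|^{p'}$ and $q(s,\nu)$ on the compact set of triples $(s,\ell/\rho,\nu)$ with $e(s)=1$, $|\ell/\rho|\le Ls$ and $|\nu|=1$. This proves (7).

*Case (F).* Work in a coordinate ball containing $B(y,\rho)$. The function $\mathcal F(z,\xi)=F(z,\xi)^p$ is $C^1$, and $s_u(\omega)^p=\mathcal F(u,du\,\omega)$. For small $t\ge0$ put $u_t=u+t\phi\,(y-u)$. By Euler's identity,
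$$
\partial_t\big|_{t=0}\mathcal F(u_t,du_t\,\omega)=\phi\,\mathcal F_z\cdot(y-u)-p\phi\,\mathcal F+d\phi(\omega)\,\mathcal F_\xi\cdot(y-u).
$$
For $\rho_0$ small, $|\mathcal F_z\cdot(y-u)|\le C\rho\mathcal F\le(p-1)\mathcal F$. Minimality therefore gives (8) with
$$
J=\int_S\big(\mathcal F_\xi(u,du\,\omega)\cdot(y-u)\big)\,\omega\,d\omega .
$$
The first bound in (7) is again immediate. If $q(s_u,\nu)=0$, then $du\,\nu=0$, and the same reflection gives $\langle J,\nu\rangle=0$. Apply (K) in the variables $(u,du,(y-u)/\rho,\nu)$, normalized by $e(s_u)=1$. ∎

## 6. Proof of Theorem 2(a)

The cutoff $\chi$ produces an error on the set where $u$ is far from $y$. We control it by higher integrability, using mollification with a variable radius as in [SU].

**Lemma 8.** *There are $\varepsilon_1,\sigma>0$, depending only on the data, such that $\Theta(x,r)\le\varepsilon_1$ implies*
$$
\Big(r^{-m}\int_{B_{r/4}(x)}e^{1+\sigma}\Big)^{1/(1+\sigma)}\le Cr^{-p}\,\Theta(x,r).
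$$

*Proof.* By Lemma 5, every ball $B_t(z)\subset B_{r/2}(x)$ satisfies
$$
\Theta(z,t)\le\Theta(z,r/2)\le C\varepsilon_1.\tag{9}
$$
Fix such a ball $B_R(z)$ and use normal coordinates $\xi$ at $z$. Let $R/2\le a<b\le R$ and $c=(a+b)/2$. With a standard mollifier $\vartheta$ supported in the unit ball, set
$$
h(\xi)=\tfrac12\min\{b-c,\,(b-|\xi|)_+\},\qquad w(\xi)=\int u(\xi+h(\xi)\xi')\,\vartheta(\xi')\,d\xi' .
$$

For $|\xi'|\le1$, the map $\xi\mapsto\xi+h(\xi)\xi'$ is $2$-bi-Lipschitz. It is the identity outside $B_b$ and moves points by at most $(b-a)/4$. Hence $w$ is a Sobolev map into the closed convex hull of $X$, it equals $u$ outside $B_b$, and
$$
\int_{B_b\setminus B_c}|Dw|^p\le C\int_{B_b\setminus B_a}|Du|^p .
$$
On $B_c$, the map $w$ is a convolution at scale $(b-a)/4$. So, for every $y\in X$,
$$
\int_{B_c}|Dw|^p\le C(b-a)^{-p}\int_{B_R}d(u,y)^p .
$$

For $\xi\in B_b$, the coordinate ball of radius $h(\xi)$ about $\xi$ lies in the geodesic ball $B_{2h(\xi)}(\xi)\subset B_b$. Thus (1) and (9) give $\operatorname{dist}(w(\xi),X)\le C\varepsilon_1^{1/p}$, which is less than $\rho_1$ for $\varepsilon_1$ small. Comparing $u$ with $\Pi\circ w$ yields
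$$
E(u,B_a)\le C\big(E(u,B_b)-E(u,B_a)\big)+C(b-a)^{-p}\int_{B_R}d(u,y)^p .
$$
Add $CE(u,B_a)$ to both sides and divide by $C+1$. The standard iteration lemma [Giu, Lemma 6.1] then gives $E(u,B_{R/2})\le CR^{-p}\int_{B_R}d(u,y)^p$. By (1),
$$
R^{-m}\int_{B_{R/2}(z)}|Du|^p\le C\Big(R^{-m}\int_{B_R(z)}|Du|^{p_0}\Big)^{p/p_0}
$$
for all $B_R(z)\subset B_{r/2}(x)$. Gehring's lemma [Giu, Theorem 6.6] and a covering of $B_{r/4}(x)$ finish the proof. ∎

**Proposition 9.** *There are $\varepsilon_2>0$ and $\mu\in[3/4,1)$, depending only on the data, such that $\Theta(x,r)\le\varepsilon_2$ implies $\Theta(x,r/8)\le\mu\,\Theta(x,r)$.*

*Proof.* Write $\theta=\Theta(x,r)$, which we may assume positive, and $\Delta=\theta-\Theta(x,r/8)$. Let $K\ge1$ be a constant chosen below. Put
$$
\rho=K\theta^{1/p},\qquad\varepsilon_2=\min\{\varepsilon_1,(\rho_0/K)^p\},
$$
so that $\rho\le\rho_0$. The constants $C$ below do not depend on $K$ or $\eta$.

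By (1), there is $y\in X$ with $r^{-m}\int_{B_{r/4}}d(u,y)^p\le C\theta$. The set $G=B_{r/4}\cap\{d(u,y)\ge\rho/4\}$ therefore has measure at most $CK^{-p}r^m$. Lemma 8 and Hölder's inequality give
$$
r^{p-m}\int_Ge\le CK^{-\beta}\theta,\qquad\beta=\frac{p\sigma}{1+\sigma}.\tag{10}
$$

Choose cutoffs with values in $[0,1]$ as follows. Let $\chi$ be $4/\rho$-Lipschitz, equal to $1$ on $B(y,\rho/4)$ and to $0$ outside $B(y,\rho/2)$. Let $\zeta$ be a *radial* $8/r$-Lipschitz function, equal to $1$ on $B_{r/8}$ and to $0$ outside $B_{r/4}$.

By (7), $|J|\,|\nabla(\chi\circ u)|\le Ce\mathbf 1_G$ on $B_{r/4}$. Since $\nabla\zeta$ is parallel to $\nu$, inequality (8) gives
$$
\int_{B_{r/8}}e\le C\int_Ge+\frac8r\int_A|\langle J,\nu\rangle|,\qquad A=B_{r/4}\setminus B_{r/8}.
$$
By (7), Hölder's inequality and (4),
$$
r^{p-m-1}\int_A|\langle J,\nu\rangle|\le C\rho\Big(r^{p-m}\int_A\big(\eta e+C_\eta q(s_u,\nu)\big)\Big)^{1/p'}\le CK\theta^{1/p}(\eta\theta+C_\eta\Delta)^{1/p'} .
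$$
Together with (10), this gives
$$
\Theta(x,r/8)\le CK^{-\beta}\theta+CK\eta^{1/p'}\theta+CKC_\eta^{1/p'}\theta^{1/p}\Delta^{1/p'} .
$$

Choose $K$, and then $\eta$, so that each of the first two terms is at most $\theta/4$. Young's inequality bounds the last term by $\theta/4+C_*\Delta$. Thus
$$
\Theta(x,r/8)\le\tfrac34\theta+C_*\big(\theta-\Theta(x,r/8)\big).
$$
Filling the hole proves the claim with $\mu=(C_*+3/4)/(C_*+1)$. ∎

*Proof of Theorem 2(a).* Define $\alpha\in(0,1)$ by $8^{-p\alpha}=\mu$. If $\varepsilon_0$ is small, then $\Theta(z,r/4)\le C\theta\le\varepsilon_2$ for all $z\in B_{3r/4}(x)$. Iterating Proposition 9 gives $\Theta(z,t)\le C\theta(t/r)^{p\alpha}$ for $t\le r/4$. Morrey's Dirichlet growth theorem applies to each coordinate $u^i$ with the same constant. Taking the supremum over $i$ gives the estimate. ∎

## 7. The singular set

Let $\Sigma$ be the set of points having no neighbourhood on which $u$ has an $\alpha$-Hölder representative. It is closed. If $p=m$, then $\Theta(x,r)\to0$ as $r\to0$ at every point, so $\Sigma$ is empty. Assume now that $p<m$.

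We use the following case of Luckhaus's lemma [Lu, Lemma 1], in which one of the two boundary maps is constant.

> Given $m,p,N,A$ and $\gamma>0$, there is $\delta>0$ with the following property. Let $Z\subset\mathbb R^N$ be closed, $c\in Z$, and $f\in W^{1,p}(S^{m-1},Z)$, with $\int|\nabla f|^p\le A$ and $\int|f-c|^p\le\delta$. Then $f$ has an extension $\bar f\in W^{1,p}(B_1,\mathbb R^N)$ with $\int|\nabla\bar f|^p\le\gamma$ and $\operatorname{dist}(\bar f,Z)\le\gamma$ almost everywhere.

Our target is not given as a subset of $\mathbb R^N$, so we apply this to a finite-dimensional approximation.

**Lemma 10.** *For every $\Lambda$ there is $\delta_0=\delta_0(\mathrm{data},\Lambda)>0$ such that $\Theta(x,r)\le\Lambda$ and $O(x,r)\le\delta_0$ imply $x\notin\Sigma$.*

*Proof.* Identify $B_r(x)$ with the Euclidean unit ball by rescaled normal coordinates. Then $\int|Du|^p\le C\Lambda$, and $\int d(u,y)^p\le C\delta_0$ for some $y\in X$.

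Let $0<\lambda<\min\{1/8,\rho_1/3\}$. Choose a maximal $\lambda$-separated set $y_1,\dots,y_N$ in $X$; then $N\le C(\lambda)$. Normalize the functions $(2-d(\cdot,y_i)/\lambda)_+$ to a partition of unity $a=(a_i):X\to\mathbb R^N$. Define the linear map $b:\mathbb R^N\to\ell^\infty$ by $b(t)=\sum t_iy_i$, and put $T=b\circ a$. Then
$$
\operatorname{Lip}a\le C/\lambda,\qquad\|b\|\le C(\lambda),\qquad\|Tz-z\|\le2\lambda,\qquad\operatorname{Lip}T\le C .
$$
The last constant is independent of $\lambda$. For $d(z,z')\ge\lambda$ this follows from the third bound. For $d(z,z')<\lambda$, write $Tz-Tz'=\sum(a_i(z)-a_i(z'))(y_i-z)$. By doubling, this sum has at most $C$ nonzero terms, each of norm at most $Cd(z,z')$.

Choose an annulus of width $2\lambda$ in $B_1\setminus B_{1/2}$ on which $\int|Du|^p\le C\lambda\Lambda$. By Fubini, its inner half contains a sphere $\partial B_t$ on which the trace $f$ of $a\circ u$ is in $W^{1,p}$ and satisfies
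$$
\int_{\partial B_t}|\nabla f|^p\le C(\lambda)\Lambda,\qquad\int_{\partial B_t}|f-a(y)|^p\le C(\lambda)\delta_0 .
$$
Apply Luckhaus's lemma with $Z=a(X)$. If $\delta_0$ is small in terms of $\lambda$, $\Lambda$ and the data, we obtain an extension $\bar f$ to $B_t$ with
$$
\int_{B_t}|D(b\circ\bar f)|^p\le\lambda,\qquad\operatorname{dist}(b\circ\bar f,X)\le3\lambda .
$$

Define $w=b\circ\bar f$ on $B_t$, and
$$
w=u+\Big(1-\frac{|\xi|-t}{\lambda}\Big)_+(T\circ u-u)\qquad\text{for }|\xi|>t .
$$
The traces agree on $\partial B_t$, and $w=u$ outside $B_{t+\lambda}$. Also $\operatorname{dist}(w,X)\le3\lambda<\rho_1$, and $|Dw|\le C(|Du|+1)$ on $B_{t+\lambda}\setminus B_t$. Comparison with $\Pi\circ w$ gives
$$
(r/2)^{p-m}E(u,B_{r/2}(x))\le C\lambda(\Lambda+1).
$$
Fix $\lambda$ so that the right side is at most $\varepsilon_0$, and apply Theorem 2(a). ∎

The rest follows the quantitative stratification scheme of Cheeger and Naber [CN]; see also [NVV]. It does not require limits of minimizers to be minimizing, which lets the target vary.

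Assume $E(u,B_1(o))\le E_0$. Then $\Theta(z,r)\le\Lambda:=CE_0$ for $z\in B_{3/4}(o)$ and $r\le1/4$. Given $\delta>0$, call $z$ *pinched at scale $r$* if
$$
\Theta(z,8r)-\Theta(z,\delta r)\le\delta .
$$

**Lemma 11.** *For each $\tau\in(0,1/4]$ there is $\delta=\delta(\mathrm{data},E_0,\tau)\in(0,1/100)$ with the following property. Let $r\le\delta$, $z_0\in B_{1/2}(o)$ and $z_1,\dots,z_{k+1}\in\overline B_r(z_0)$. Suppose that, in normal coordinates at $z_0$, each $z_a$ with $a\ge1$ has distance at least $\tau r$ from the span of the preceding points. If $z_0,\dots,z_k$ are pinched at scale $r$, then $z_{k+1}\notin\Sigma$.*

*Proof.* Suppose there are counterexamples with $\delta_j\to0$. The domains, and in case (A) the targets $X_j$, may depend on $j$. Rescale normal coordinates at $z_{0,j}$ by $r_j$. We obtain maps $u_j:B_{10}\subset\mathbb R^m\to X_j$ of bounded energy, for metrics converging uniformly to the Euclidean metric.

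The $X_j$ have bounded diameter and are uniformly doubling. So they embed isometrically in one compact set $Z\subset\ell^\infty$ [Gr, §6]. By Rellich's theorem [KS, Theorem 1.13], a subsequence converges in $L^p$ to some $u_\infty\in W^{1,p}(B_{10},Z)$, and each coordinate converges weakly in $W^{1,p}$. We may also assume $z_{a,j}\to z_a$. The limit points are affinely independent, and $z_0=0$.

Fix $a\le k$, and let $\nu_{a,j}$ be the radial unit field centred at $z_{a,j}$. Pinching, (4) and (2) imply
$$
s_{u_j}(\nu_{a,j})\to0\quad\text{in }L^p_{\rm loc}(B_4\setminus\{z_a\}).
$$
The distance functions from $z_{a,j}$ converge uniformly on $B_4$ to $|\xi-z_a|$, and the Euclidean lengths of their gradients converge uniformly to $1$. So the gradients converge strongly in $L^2$, and hence in $L^{p'}$. Passing to the limit gives $du_\infty^i(\xi-z_a)=0$ almost everywhere in $B_4$, for every $i$ and every $a\le k$.

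Let $W=\operatorname{span}(z_1,\dots,z_k)$, and let $\xi^\perp$ be the component of $\xi$ orthogonal to $W$. It follows that $u_\infty$ has zero derivative along $W$ and along $\xi^\perp$. Near $z_{k+1}\notin W$, it is therefore a $W^{1,p}$ function $\tilde u$ of $\xi^\perp/|\xi^\perp|$ alone. This variable ranges over a sphere of dimension $m-k-1=\lfloor p\rfloor$. Hence, with $D_{ct}$ a spherical cap of radius comparable to $t$,
$$
t^{p-m}\int_{B_t(z_{k+1})}|Du_\infty|^p\le C(\tau)\,t^{p-\lfloor p\rfloor}\int_{D_{ct}}|D\tilde u|^p\longrightarrow0\qquad(t\to0).
$$

By (1), we can fix a small $t$ for which $O(z_{k+1},t)$, computed for $u_\infty$, is less than $\delta_0$. By $L^p$ convergence, the same holds for $u_j$ at $z_{k+1,j}$ when $j$ is large. Lemma 10 then shows that $z_{k+1,j}$ is a regular point, a contradiction. ∎

*Proof of Theorem 2(b).* Let $\Sigma'=\Sigma\cap B_{1/2}(o)$. Fix $\tau$, take $\delta$ from Lemma 11, and put $r_j=\delta\tau^j$. The intervals $(\delta r_j,8r_j)$ have overlap bounded in terms of $\delta$. By monotonicity, each point of $\Sigma'$ fails to be pinched at no more than $N=N(\mathrm{data},E_0,\tau)$ of the scales $r_j$.

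Any subset of $\Sigma'$ of diameter at most $r_j$ splits into $C_m\tau^{-m}$ sets of diameter at most $r_{j+1}$, where $C_m$ depends only on $m$. If all its points are pinched at scale $r_j$, then $C_m\tau^{-k}$ sets suffice. Indeed, choosing points $z_0,z_1,\dots$ greedily and applying Lemma 11 shows that the subset lies within $\tau r_j$ of a $k$-plane in normal coordinates.

Given $l$, classify the points of $\Sigma'$ by the set of indices $j<l$ at which they are not pinched. There are at most $(l+1)^N$ classes. Each is covered by at most
$$
C_m\delta^{-m}\tau^{-mN}(C_m\tau^{-k})^l
$$
sets of diameter at most $r_l$. Choosing $\tau$ with $C_m\le\tau^{-\eta/2}$ proves the covering estimate.

Now let $k=0$ and take $\tau=1/4$. By Lemma 11, the distances from a point $z\in\Sigma'$ to the other points of $\Sigma'$ meet at most $N$ of the intervals $(r_{j+1},r_j]$.

Let $C'=C'(m)$ be such that every subset of $B_1(o)$ splits into $C'$ sets with at most one eighth of its diameter. Suppose a finite set $S_0\subset\Sigma'$ of diameter at most $\delta$ has more than $(C')^N$ points. Then there are sets $S_0\supset\dots\supset S_N$ whose diameters $d_i$ are positive and satisfy $d_{i+1}\le d_i/8$. For $z\in S_N$, each $S_i$ contains a point whose distance from $z$ lies in $[d_i/2,d_i]$. These $N+1$ distances lie in distinct intervals $(r_{j+1},r_j]$, a contradiction. Hence $\#\Sigma'\le C_m\delta^{-m}(C')^N$. ∎

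Theorem 1 follows by rescaling $g$ near each point and letting $\eta\to0$.

## 8. Normed targets: proof of Theorem 3

**(a)** Mollified maps stay in $V$, so Lemma 8 holds with no retraction and no smallness assumption. In case (F) of Lemma 7 we have $\mathcal F_z=0$, so that lemma holds for every $\rho>0$. Proposition 9 therefore holds on every ball, and Morrey's theorem gives the result.

**(b)** Let $V$ be the space of symmetric trace-free $m\times m$ matrices, with
$$
\|A\|^2=\|A\|_1^2+\epsilon\operatorname{tr}A^2,\qquad\epsilon=\tfrac1{20},
$$
where $\|\cdot\|_1$ is the trace norm. This norm is strictly convex, and so uniformly convex. We pair matrices by $\langle A,B\rangle=\operatorname{tr}AB$. Write $r=|x|$ and $\theta=x/r$, and define
$$
u(x)=\theta\otimes\theta-\tfrac1mI .
$$
This map is bounded, lies in $W^{1,2}_{\rm loc}$, and is discontinuous at $0$. We prove minimality by constructing a divergence-free subgradient of the energy density.

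Write a unit vector as $\omega=\tau\theta+\sqrt{1-\tau^2}\,\xi$, with $\xi\perp\theta$ and $|\xi|=1$. Put
$$
Q=\theta\otimes\xi+\xi\otimes\theta,\qquad P=I-\theta\otimes\theta-\xi\otimes\xi .
$$
Then $\partial_\omega u=r^{-1}\sqrt{1-\tau^2}\,Q$. For $0\le c\le1$, the matrix $Q-c\operatorname{sgn}(\tau)P$ has operator norm $1$, and its pairing with $Q$ is $2=\|Q\|_1$. It is therefore a subgradient of the trace norm at $\partial_\omega u$. Consequently
$$
a(x,\omega)=(2+\epsilon)\partial_\omega u-2c\,r^{-1}\sqrt{1-\tau^2}\,\operatorname{sgn}(\tau)P
$$
satisfies
$$
\tfrac12\|\partial_\omega u+B\|^2\ge\tfrac12\|\partial_\omega u\|^2+\langle a,B\rangle\qquad\text{for all }B\in V.\tag{11}
$$

Let $\sigma_i$ be the trace-free part of $\int_Sa\,\omega_i\,d\omega$. The matrix $P$ is even in $\xi$, and its average over $\xi$ is $\frac{m-2}{m-1}(I-\theta\otimes\theta)$. The trace-free part of $I-\theta\otimes\theta$ is $-u$. Hence
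$$
\sigma_i=\frac{2+\epsilon}{m}\,\partial_iu+2c\,\kappa_m\frac{m-2}{m-1}\,\frac{x_i}{r^2}\,u,
$$
where
$$
\kappa_m=\int_S|\tau|\sqrt{1-\tau^2}\,d\omega=\frac{2\,\Gamma(m/2)}{m\sqrt\pi\,\Gamma((m-1)/2)} .
$$
The entries of $u$ are spherical harmonics of degree two, extended with homogeneity zero, so $\Delta u=-2mr^{-2}u$. Also $\sum_i\partial_i(x_ir^{-2}u)=(m-2)r^{-2}u$. Thus, off the origin,
$$
\sum_i\partial_i\sigma_i=2(c\,b_m-2-\epsilon)\,r^{-2}u,\qquad b_m=\kappa_m\frac{(m-2)^2}{m-1}.
$$

Both $\Gamma(m/2)/\Gamma((m-1)/2)$ and $(m-2)^2/(m(m-1))$ increase with $m$. So for $m\ge13$,
$$
b_m\ge b_{13}=\frac{693}{3328}\cdot\frac{121}{12}>2.09>2+\epsilon .
$$
We may therefore take $c=(2+\epsilon)/b_m<1$. Then $\sigma$ is divergence-free off the origin. Since $|\sigma|\le C/r$, it lies in $L^2_{\rm loc}$ and is weakly divergence-free on $\mathbb R^m$.

For $\varphi\in W^{1,2}(\mathbb R^m,V)$ supported in a bounded open set $\Omega$, inequality (11) now gives
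$$
E(u+\varphi,\Omega)-E(u,\Omega)\ge2\int\sum_i\langle\sigma_i,\partial_i\varphi\rangle=0 .
$$
So $u$ is a minimizer. ∎

Small multiples of this map are discontinuous minimizers of arbitrarily small energy on $B_1$, with values in the closed unit ball of $V$. That ball is compact, doubling and a Lipschitz retract of $\ell^\infty$. So monotonicity and the retraction of Lemma 6 do not by themselves imply $\varepsilon$-regularity, and the splitting estimate (7) cannot be dropped.
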